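\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\tO}{\widetilde{O}}

\begin{document}

\title[Length spectra of mapping class group orbits]{Every mapping class group orbit of closed curves is unmarked length spectrally rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed hyperbolic surface is determined up to isometry by the set of lengths of its closed geodesics of any one topological type, filling types included. The same holds for the geodesics with at most $k$ self-intersections, for every finite $k$. This answers a question of Aougab, Lahn, Loving, and Miller for all families of bounded self-intersection number. The proof tracks non-simple curves by simple multicurves precisely enough to turn coincidences of lengths into affine maps between lattices.
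\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The lengths of all closed geodesics do not determine a closed hyperbolic surface. Counterexamples go back to Vign\'eras \cite{Vig80} and Sunada \cite{Sun85} and exist in every genus $g\geq4$ \cite{Bus92}. Aougab, Lahn, Loving, and Miller \cite[\S1]{ALLM22} asked for which mapping class group invariant sets $\G$ of closed curves the unmarked lengths of the curves in $\G$ do determine the surface. They singled out the sets $\G_k$ of curves with at most $k$ self-intersections, and built isospectral pairs that are told apart by $\G_k$ for every finite $k$. Other results in the literature concern $k=\infty$ or $k=0$, and either generic or special surfaces. Wolpert \cite{Wol79} proved generic rigidity for $k=\infty$. Baik, Choi, and Kim \cite{BCK20} proved it for $k=0$; see also the recent work of Battista, Le Quellec, and Souto \cite{BLS26}. One-holed tori are treated in \cite{Haa85,BSe88}, and certain Sunada pairs in \cite{Mau13}. In this paper we answer the question for every finite $k$, and for every individual orbit, on all closed orientable hyperbolic surfaces.

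An orbit of non-simple curves comes with no linear coordinates in which length is convex, and distinct non-simple curves can have the same length in every metric. We get around this with a statement resembling the tracking principle of Arana-Herrera \cite{Ara21}. He shows that, outside a sparse set of mapping classes, a curve in a given orbit can be replaced by a measured foliation at the cost of a power saving error in its length. To detect equalities of lengths we need much smaller errors, so we prove a different tracking theorem. Every curve in $\G_k$ can be replaced by an \emph{integral} foliation, and the resulting errors take only polynomially in $R$ many values at precision $e^{-R}$.

\subsection*{Statement of the main theorem.} Surfaces are closed, connected, and orientable, and isometries may reverse orientation. A \emph{closed curve} is a non-trivial unoriented free homotopy class. A \emph{bounded family} is a non-empty, mapping class group invariant subset of $\G_k$ for some finite $k$. Examples are $\G_k$ itself and the orbit of any closed curve. For a hyperbolic surface $X$ let
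\[
\LL_\G(X):=\{\ell_X(\gamma) : \gamma\in\G\}\subseteq\R.
\]
This set records neither markings nor multiplicities.

\begin{theorem}\label{theo:main}
Let $X$ and $Y$ be closed hyperbolic surfaces and $\G$, $\G'$ be bounded families on $X$, $Y$. If $\LL_\G(X)$ and $\LL_{\G'}(Y)$ agree outside a finite set, then $X$ and $Y$ are isometric.
\end{theorem}

In particular, in genus $g\geq4$, the $\G_k$-length spectrum determines every hyperbolic metric if and only if $k<\infty$.

\subsection*{Counting missing lengths.} Theorem \ref{theo:main} follows from a one-sided estimate.

\begin{theorem}\label{theo:main2}
Let $X,Y,\G,\G'$ be surfaces and bounded families as above. Suppose $X$ has genus $g$, $Y$ has genus at most $g$, and $X$ and $Y$ are not isometric. Then there is $c>0$ such that, for all large $L$,
\[
\big|\,[0,L]\cap\LL_\G(X)\setminus\LL_{\G'}(Y)\,\big|\geq c\cdot L^{3g-3}.
\]
\end{theorem}

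\begin{remark}
The genus condition cannot be dropped. Suppose $Y$ covers $X$ and $\gamma$ lies in a characteristic subgroup of $\pi_1(X)$ contained in $\pi_1(Y)$. Then each curve in the orbit of $\gamma$ lifts to $Y$ with the same length and no more self-intersections.
\end{remark}

\subsection*{Sketch of the proof of Theorem \ref{theo:main2}.} Equalities of lengths are polynomial conditions, so we may take $X$ to be defined over a number field. We twist a curve of $\G$ moderately along one pants decomposition and then heavily along another one, $P$. The lengths of these test curves are exponentially close to the values of one affine function on $\Z^{6g-6}$. By a theorem of Bombieri, Masser, and Zannier we can make the coefficients of its linear part rationally independent.

Suppose half of these lengths occur on $Y$. First, the tracking theorem places many of them near the values of a second affine function. Baker's theorem then forces the matching between the two lattices to be affine. Second, the length function of $Y$ is nearly linear on the image of this map. With the Thurston form we deduce that the matched curves spiral around a pants decomposition $P'$. Third, we show that a test curve and its match have the same length after \emph{arbitrary} twists along $P$ and $P'$. These identities determine the Fenchel--Nielsen coordinates of $Y$.

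The dynamical estimates of \cite{Ara21} are not used. We take from that paper the regularity statements of its Appendix B. Resolving crossings to compare an orbit with simple multicurves is an idea of Erlandsson and Souto \cite{ES16}. The polynomial bounds behind Proposition \ref{prop:cells} and Theorem \ref{theo:track} follow Birman and Series \cite{BS85}. Extreme flatness of length near simple curves was observed on punctured tori by McShane and Rivin \cite{MR95}, and asymptotic linearity in Fenchel--Nielsen coordinates is central in \cite{Mir16}. Dehn twist sequences were applied to simple length spectra in \cite{MP08,BCK20}.

\subsection*{Organization of the paper.} Length in train track coordinates is the subject of \S2, and \S3 contains the tracking theorem. In \S4 we study traces under twisting, and in \S5 we construct the test curves. The matching argument occupies \S6. The main results are deduced in \S7. Appendix A proves the rational independence statement.

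\subsection*{Notation.} Both $A\preceq B$ and $A=O(B)$ indicate a bound by a constant multiple of $B$, and $A\asymp B$ means $A\preceq B\preceq A$. Unless stated otherwise, constants, including $c,C>0$, may depend on the surfaces, on $k$, and on data declared fixed. The Dehn twist along $c$ is $T_c$. A \emph{multicurve} is a simple multicurve with non-negative integer weights. Boxes of parameters consist of integer points.

\section{Length functions in train track coordinates}

\subsection*{Outline of this section.} Fix a closed hyperbolic surface $Y$ and write $\ell=\ell_Y$. We approximate $\ell$ by few linear functions in Proposition \ref{prop:cells}. In Proposition \ref{prop:flat} we show that near linearity forces small intersection numbers.

\subsection*{Train tracks.} Our train tracks are maximal, trivalent, and birecurrent. See \cite{PH92} for the following facts. The real weights on $\tau$ satisfying the switch conditions form a space $W(\tau)$ of dimension $3|\chi(Y)|$. Its non-negative cone $V(\tau)$ embeds in the space of measured laminations, and finitely many such cones cover that space. Integer points of $V(\tau)$ are multicurves, and $\ell(y)\asymp|y|$ on $V(\tau)$. Distinct disjoint curves carried by $\tau$ are linearly independent. Lifted train paths are uniform quasi-geodesics, and two of them never meet again after diverging.

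\begin{theorem}[{\cite[Theorem A.1]{Mir04}, \cite[Theorem B.1, Proposition B.4]{Ara21}}]\label{theo:convex}
For every geodesic current $\alpha$, the function $i(\alpha,\cdot)$ is convex and $O(\ell(\alpha))$-Lipschitz on $V(\tau)$. In particular, $\ell$ is convex and Lipschitz on $V(\tau)$.
\end{theorem}

Multicurves $x,y\in V(\tau)$ can be drawn transverse to the ties of a neighborhood of $\tau$. They can moreover be put in minimal position, because both sides of a bigon follow the same train path and so the bigon can be removed along ties. Smoothing all crossings transversely to the ties produces $x+y$. Give a crossing a sign according to whether this smoothing turns left or right from $x$ onto $y$. In any drawing, the sum of the signs is the \emph{Thurston form} $\omega(x,y)$. This is a non-degenerate rational skew form on $W(\tau)$ \cite[\S3.2]{PH92}, and $|\omega(x,y)|\leq i(x,y)$.

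\begin{lemma}\label{lem:coherent}
Let $y\in V(\tau)$ be a multicurve, $c\in V(\tau)$ a simple closed curve, and $r\geq0$ an integer.
\begin{enumerate}
\item If $y$ and $c$ can be drawn with all crossings of one sign, then $y+r|\omega(y,c)|\,c=T_c^{\pm r}y$, where the choice of $\pm$ depends only on that sign.
\item If $r\geq i(y,c)$, then $i(y+rc,c)=|\omega(y,c)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the description of a Dehn twist by surgery with parallel copies of $c$. For (2), the integers $i(y+rc,c)$ are non-increasing in $r$ and at least $|\omega(y+rc,c)|=|\omega(y,c)|$. When this inequality is strict, two consecutive crossings along $c$ in minimal position have opposite signs. Smoothing them with $c$ creates a strand that enters and leaves a neighborhood of $c$ on the same side. So the next term of the sequence is strictly smaller.
\end{proof}

\subsection*{Approximation by linear functions.}

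\begin{proposition}\label{prop:cells}
For every $R\geq2$, the cone $V(\tau)$ is a union of $O(R^C)$ convex cones, on each of which $\ell(y)=\lambda(y)+O(e^{-R}|y|)$ for some linear function $\lambda$.
\end{proposition}

\begin{proof}
Let $n\asymp R$ be an integer. For an oriented train path $w$ whose lift has successive switches $p_0,\dots,p_n$, put $c(w):=d(p_0,p_n)-d(p_1,p_n)$. Extend $w$ to a train ray with endpoint $\xi$. Since $p_n$ is within bounded distance of the geodesic ray $[p_0,\xi)$, the number $c(w)$ is within $O(e^{-cn})$ of the Busemann cocycle of $(p_0,p_1)$ at $\xi$. Choose $n$ with $cn\geq R$. Along one period of a closed train path, these cocycles add up to the length of its geodesic. Hence, for a multicurve $y$,
\[
2\ell(y)=\sum_w c(w)N_w(y)+O(e^{-R}|y|),
\]
where $N_w(y)$ is the number of times $y$, with either orientation, runs over $w$.

Represent each branch by a rectangle whose height is its weight. Lay the rectangles of $w$ side by side in the plane, glued as at the switches. Then $N_w(y)$ is the length of the intersection of their vertical ranges. The endpoints of these ranges are linear forms in the weights with integer coefficients of size $O(n)$. So every $N_w$ is linear on each face of the arrangement of all linear hyperplanes with integer coefficients of size $O(n)$. There are $O(n^C)$ faces, and rational points are dense in each. The estimate extends to the whole face by homogeneity and continuity.
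\end{proof}

\subsection*{Near linearity and intersection numbers.} A hyperbolic translation of length $l$ moves a point at distance $r$ from its axis by the distance $s$ given by
\begin{equation}\label{eq:disp}
\sinh(s/2)=\cosh(r)\sinh(l/2).
\end{equation}
Thus an essential closed path on $Y$ that is longer than its geodesic by at most $\eta=O(1)$ lifts to within $O(\sqrt\eta)$ of the corresponding axis.

\begin{proposition}\label{prop:flat}
There is $\eta_0>0$ with the following property. Let $L\geq1$, let $x,y\in V(\tau)$ be multicurves of length at most $L$, and let $0<\eta\leq\min\{\eta_0,L^{-4}\}$. If $\ell(x)+\ell(y)-\ell(x+y)\leq\eta$, then
\[
i(x,y)\preceq\frac{\ell(x)\,\ell(y)}{\log(1/\eta)}.
\]
\end{proposition}

\begin{proof}
As $\ell$ is subadditive, the hypothesis passes to any component of $x$ paired with any component of $y$. So assume $x$ and $y$ are intersecting simple closed geodesics. Minimal position is unique up to isotopy, so $x+y$ is represented by a smoothing of $x\cup y$. By \eqref{eq:disp}, $x\cup y$ lies within $r=O(\sqrt\eta)$ of the geodesic multicurve $z$ representing $x+y$.

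Let $\tilde x,\tilde y$ be lifts crossing at $p$. Only $O(L)$ lifts of $z$ meet the ball of radius $2$ about $p$. So one of them, $\zeta$, is within $r$ of a segment of $\tilde x$ of length $\succeq1/L$ in the unit ball about $p$. The hyperbolic sine of the signed distance from $\tilde x(s)$ to $\zeta$ has the form $Ae^s+Be^{-s}$, where $\tilde x(0)=p$. Therefore $A,B=O(Lr)$, and $\tilde x$ is $O(Lr)$-close to $\zeta$ at $p$ in position and direction. Likewise $\tilde y$ is $O(Lr)$-close to a lift $\zeta'$. Since $\zeta$ and $\zeta'$ do not cross, the acute angle between $\tilde x$ and $\tilde y$ is $O(Lr)=O(\eta^{1/4})$.

It follows that $\tilde x$ and $\tilde y$ stay within half the injectivity radius of each other for a time $\succeq\log(1/\eta)$. Each crossing thus accounts for a subset of $x\times y$ of area $\succeq\log(1/\eta)$, made of pairs closer than the injectivity radius. Such a pair determines the two lifts up to a deck transformation. So these subsets are disjoint, while $x\times y$ has area $\ell(x)\ell(y)$.
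\end{proof}

\section{Tracking closed curves by multicurves}

\subsection*{Outline of this section.} We keep $Y$, fix $k$, and prove Theorem \ref{theo:track}, the tracking theorem used in this paper.

\subsection*{Thin sets.} Call a subset of a Euclidean space \emph{thin} if for all $R\geq2$ it is covered by $O(R^C)$ balls of radius $e^{-R}$. Finite unions, finite products, and Lipschitz images of thin sets are thin.

\begin{theorem}[{\cite[\S2]{BS85}}]\label{theo:BS}
Fix a compact set $K\subseteq\mathbf H^2$. For $R\geq 2$, there are $O(R^C)$ deck transformations $\varphi$ of $Y$ such that $K$ and $\varphi K$ are joined by a geodesic segment of length at most $R$ whose projection has at most $k$ self-crossings. In particular, $O(R^C)$ curves of $\G_k$ have length at most $R$.
\end{theorem}

Hence $\{e^{-\ell(\beta)}:\beta\in\G_k\}$ is thin. Next, describe oriented geodesics by their unit normals in the hyperboloid model. The lifts of curves of $\G_k$ that meet $K$ then form a thin set. Indeed, curves of length at most $2R$ contribute $O(R^C)$ lifts. A lift of a longer curve is determined up to $O(e^{-R})$ by the translates of a fundamental domain it visits at times $\pm R$. Taking inner products, we see that the cosines of the crossing angles between geodesics of $\G_k$ form a thin set.

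\subsection*{The tracking theorem.}

\begin{theorem}\label{theo:track}
There is a thin set $\mathcal D\subseteq\R$ such that to every $\beta\in\G_k$ one can assign a multicurve $y$ with
\[
\ell(\beta)-\ell(y)\in\mathcal D,\qquad i(\beta,\alpha)=i(y,\alpha)+O(\ell(\alpha))\ \text{ for every closed curve }\alpha.
\]
\end{theorem}

\begin{proof}
Regard $\beta$ as a system of primitive closed geodesics, treating a power as parallel copies. Pick a crossing and smooth it so that the two corners have turning angle $\theta\leq\pi/2$. Tighten the result to geodesics, again treating powers as parallel copies. A closed path with one or two corners is essential, and the number of transverse crossings has decreased. So at most $k$ steps lead to a multicurve $y$, and it suffices to analyze one step.

A new component has either one side, of length $s=a$, or two sides, of total length $s=a+b$. Each side is a geodesic loop, so $a,b\succeq1$. Multiplying translations and rotations, the length $l$ of its geodesic satisfies $2\cosh(l/2)=e^{s/2}\Pi$, where, respectively,
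\[
\Pi=\cos\tfrac\theta2\,(1+e^{-a}),\qquad
\Pi=\cos^2\tfrac\theta2\,(1+e^{-a-b})\pm\sin^2\tfrac\theta2\,(e^{-a}+e^{-b}).
\]
The second expression is at least $\frac12(1-e^{-a})(1-e^{-b})$. So $\Pi\asymp1$ in both cases, and $\Pi^2-4e^{-s}=\Pi^2\tanh^2(l/2)\succeq1$. Consequently
\[
l-s=2\log\Big(\tfrac12\big(\Pi+\sqrt{\Pi^2-4e^{-s}}\big)\Big)
\]
is, in each case, a bounded Lipschitz function of $\cos\theta$, $e^{-a}$, and $e^{-b}$.

The values of $\cos\theta$ form a thin set. So do those of $e^{-a}$ when the side is a closed geodesic. Otherwise the side is a loop with turning angle $\vartheta\in\{\theta,\pi-\theta\}$, homotopic to a curve of $\G_k$ of some length $l_1$. Then
\[
\operatorname{sech}^2(a/2)=\cos^2(\vartheta/2)\operatorname{sech}^2(l_1/2).
\]
As $a\succeq1$, this makes $e^{-a}$ a Lipschitz function of $\cos\vartheta$ and $e^{-l_1}$. The same applies to $b$. Thus the change of length lies in a thin set.

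Smoothing does not increase intersection numbers. Conversely, since $s-l=O(1)$, \eqref{eq:disp} puts each lifted corner within $O(1)$ of the new axis. Homotope each side, with endpoints fixed, so that it runs to the axis, along it, and back. This represents the old system by the new geodesics, each traversed once, together with $O(1)$ geodesic arcs of bounded length. Each such arc crosses $\alpha$ at most $O(\ell(\alpha))$ times.
\end{proof}

\section{Trace polynomials}

\subsection*{Outline of this section.} Let $Z$ be an oriented closed hyperbolic surface of genus $g$, let $h:=3g-3$, and let $P=\{P_1,\dots,P_h\}$ be a pants decomposition with cuff lengths $\ell_i$. We express the trace of a curve under twisting as an exponential polynomial with positive coefficients and extract information from it. Constants in this section depend only on $g$ and $k$.

\subsection*{The trace formula.} Let $x$ be a closed curve, put $m_i=m_i(x):=i(x,P_i)$, and suppose $n:=\sum m_i>0$. Then $x$ is homotopic to a broken geodesic that alternates between orthogeodesics of the pairs of pants, called its \emph{arcs}, and segments along the cuffs, one for each crossing. Let $d_j$ be the length of the $j$-th arc and $P_{i(j)}$ the cuff it arrives at. Let $\theta_j$ be the signed length of the next segment, measured to the left. This \emph{displacement} does not depend on the orientation of $x$.

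Twisting $Z$ by $u\in\R^h$ adds $u_{i(j)}$ to $\theta_j$. We normalize Dehn twists so that applying $T_P^b:=\prod T_{P_i}^{b_i}$ to $x$ has the effect of $u=(b_i\ell_i)_i$. The holonomy of $x$ is a product of translations along two perpendicular axes,
\[
\prod_{j=1}^n\begin{pmatrix}\cosh\frac{d_j}2&\sinh\frac{d_j}2\\ \sinh\frac{d_j}2&\cosh\frac{d_j}2\end{pmatrix}
\begin{pmatrix}e^{\theta_j/2}&0\\0&e^{-\theta_j/2}\end{pmatrix}.
\]
Put $\kappa_+(d):=\cosh(d/2)$ and $\kappa_-(d):=\sinh(d/2)$. After twisting by $u$, the quantity $2\cosh(\ell(x)/2)$ equals
\begin{equation}\label{eq:trace}
\Theta_x(u):=\sum_{\epsilon\in\{\pm1\}^{\Z/n}}\ \prod_{j=1}^n\kappa_{\epsilon_{j-1}\epsilon_j}(d_j)\,e^{\epsilon_j(\theta_j+u_{i(j)})/2}.
\end{equation}
All terms are positive. So the frequencies of $\Theta_x$ are exactly the points of the grid $\prod_i\{-\frac{m_i}2,-\frac{m_i}2+1,\dots,\frac{m_i}2\}$.

For $\sigma\in\{\pm1\}^h$, write the term of $\Theta_x(0)$ with $\epsilon_j=\sigma_{i(j)}$ as $e^{V^\sigma(x)/2}$. These are the coefficients at the vertices of the grid. We have
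\begin{equation}\label{eq:vertex}
V^\sigma(x)=\mathrm{const}+\sum_i\sigma_iD_i(x)+\sum_{i<j}\sigma_i\sigma_jJ_{ij}(x),
\end{equation}
where the constant depends only on the arcs, $D_i$ is the total displacement along $P_i$, and $J_{ij}\geq0$ is the sum of $\log\coth(d/2)$ over the arcs joining $P_i$ to $P_j$. If all $m_i>0$, then $\Theta_x$ determines the $D_i$ and the $J_{ij}$. We write $V$ for $V^{(1,\dots,1)}$.

\begin{lemma}\label{lem:dominant}
Suppose every $\theta_j$ has the sign $\sigma_{i(j)}$. Put $\theta_{\min}:=\min|\theta_j|$ and $B:=\max\coth^2(d_j/2)$. If $nBe^{-\theta_{\min}}\leq1$, then
\[
B^{-1}e^{-\theta_{\min}}\preceq 2\log\Theta_x(0)-V^\sigma(x)\preceq nBe^{-\theta_{\min}}.
\]
\end{lemma}

\begin{proof}
Changing $r$ of the signs $\epsilon_j=\sigma_{i(j)}$ multiplies the term by at most $(Be^{-\theta_{\min}})^r$. Changing a single sign at which $|\theta_j|$ is minimal multiplies it by at least $B^{-1}e^{-\theta_{\min}}$.
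\end{proof}

\subsection*{Identities between trace polynomials.}

\begin{lemma}\label{lem:zeros}
A non-zero real linear combination of $T$ functions $e^{\langle\xi,u\rangle}$, $\xi\in\R^h$, vanishes on at most a fraction $hT/N$ of any product of $h$ subsets of $\R$ of size $N$.
\end{lemma}

\begin{proof}
For $h=1$ this follows from Rolle's theorem. In general, group the terms by their last frequency and apply induction to one non-zero coefficient.
\end{proof}

\begin{lemma}\label{lem:perm}
Suppose all $m_i(x)>0$. Let $\beta$ be a curve on another genus $g$ surface with a pants decomposition. If $\Theta_x(u)=\Theta_\beta(Su)$ for a linear map $S$ and all $u$, then $S$ is a signed permutation matrix, and the underlying permutation matches $m(x)$ with $m(\beta)$.
\end{lemma}

\begin{proof}
By positivity, the transpose of $S$ maps the grid of $\beta$ onto the grid of $x$. The latter spans $\R^h$, so $S$ is invertible. The transpose therefore sends edges of one box to edges of the other, and consecutive grid points on an edge to consecutive grid points.
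\end{proof}

\subsection*{Curves with few self-intersections.} A \emph{seam} is a simple orthogeodesic joining two different boundary components of a pair of pants. Two seams end on each side of $P_i$, at antipodal points. Label them first and second. A crossing is of the \emph{first kind} if it uses the first seam on both sides, and of the \emph{second kind} if it uses the second seam on both sides.

\begin{lemma}\label{lem:arcs}
Let $x\in\G_k$ cross $P$.
\begin{enumerate}
\item The arcs of $x$ belong to a finite list of topological types. Given $m(x)$, there are $O(1)$ possibilities for their multiplicities.
\item If $\max m_i\leq\frac32\min m_i$, then all but $O(1)$ arcs are seams. In a pair of pants bounded by $P_i,P_j,P_l$, the seam from $P_i$ to $P_j$ has multiplicity $(m_i+m_j-m_l)/2+O(1)$.
\item Any two displacements along $P_i$ differ by at most $(k+1)\ell_i$.
\item If more than $k$ crossings of $P_i$ are of the second kind, then all crossings of $P_i$ of the first kind have the same displacement.
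\end{enumerate}
\end{lemma}

\begin{proof}
A crossing between arcs forces a self-crossing of the geodesic $x$ in the same pair of pants, so the arcs have at most $k$ crossings in total. Hence at most $k$ arcs are non-simple. They have finitely many types, since a pair of pants has finite mapping class group. The simple types of multiplicity greater than $k$ are pairwise disjoint. Their multiplicities are therefore determined by $m(x)$ and the remaining multiplicities. This gives (1).

Suppose a simple arc from a boundary component $P_i$ to itself occurs more than $k$ times. Then the simple types crossing it are absent, so $m_i\geq m_j+m_l-O(1)$. Under the hypothesis of (2) this forces $m(x)=O(1)$. Part (2) follows.

Consider two lifts of $x$ crossing one lift of $P_i$, with feet $p,p'$ on one side and $q,q'$ on the other. If $(p-p')(q-q')<0$, their endpoints are linked, and this is the only lift of a cuff they both cross. So there are at most $k$ such configurations up to deck transformations. Translating one lift along the cuff yields one configuration for each multiple of $\ell_i$ strictly between $p-p'$ and $q-q'$. This proves (3). For crossings of opposite kinds, both differences lie in $\ell_i/2+\ell_i\Z$. So at most $k$ such pairs have different displacements, which proves (4).
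\end{proof}

\section{Test curves}

\subsection*{Outline of this section.} Fix a closed oriented surface $S_g$ of genus $g \geq 2$ and a bounded family $\G\subseteq\G_k$ on it. In Proposition \ref{prop:family} we build curves in $\G$ whose lengths are nearly affine. In Proposition \ref{prop:recognize} we show that their trace polynomials determine the surface.

\subsection*{Standard coordinates.} Fix a pants decomposition $P$ whose dual graph has no loops or multiple edges if $g\geq3$, and is the theta graph if $g=2$. Label the seams as in \S4. If $g=2$, arrange that the two first seams at each $P_i$ lead to the same cuff. Choose a lift of the first seam on each side of a lift of $P_i$. The displacement $\tau_i$ between their feet is a Fenchel--Nielsen twist parameter on the Teichm\"uller space $\mathcal T_g$.

Let $m\in\Z^h$ have even sum and satisfy the strict triangle inequalities on each pair of pants, and let $t\in\Z^h$. Draw $(m_i+m_j-m_l)/2$ copies of each seam. On each side of the lift of $P_i$, number the endpoints in order by $\Z$, starting at the chosen seam. Join the endpoint $s$ on one side to the endpoint $s+t_i$ on the other. This gives Dehn--Thurston coordinates $(m,t)$ on an open cone of measured laminations, in which $T_{P_i}$ adds $m_i$ to $t_i$.

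For a curve $x$ with such coordinates, $D_i(x)\in m_i\tau_i+\frac12\ell_i\Z$. Adding the contributions of the seams gives
\begin{equation}\label{eq:V}
V(x)\in\sum_im_is_i+\sum_i\tfrac12\ell_i\Z,\qquad s_i:=\tau_i+\sum\pm\log\cosh(d/2).
\end{equation}
The last sum runs over the six seams of the two pairs of pants adjacent to $P_i$, with a plus sign for those ending on $P_i$. Call $X\in\mathcal T_g$ \emph{non-resonant} if $\ell_1,\dots,\ell_h,s_1,\dots,s_h$ are $\Q$-linearly independent logarithms of algebraic numbers. The following is proved in Appendix A.

\begin{proposition}\label{prop:nonres}
If the holonomy of $X\in\mathcal T_g$ has algebraic entries, then the mapping class group orbit of $X$ contains a non-resonant point.
\end{proposition}

Let $\U$ be the open cone over $\{|m_i-2|<\frac1{10},\ |t_i|<\frac1{10}\text{ for all }i\}$. A simple closed curve in $\U$ has crossings of both kinds with every cuff.

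\begin{lemma}\label{lem:Q}
There is a pants decomposition $Q=\{Q_1,\dots,Q_h\}\subseteq\U$ such that the vectors $m(Q_j)$ are linearly independent.
\end{lemma}

\begin{proof}
Put $\U_b:=T_P^{(b,\dots,b)}\U$. Merge the two seams on each side of each cuff and let them join the cuff turning left. This yields a standard train track which, for all $b\geq b_0$, carries $\U_b$ with weights linear in $(m,t)$. For a simple closed curve $c\in\U_{b_0}$ and large $r$ we have $T_c^rP\subseteq\U_{b_0}$. So we may choose a pants decomposition $Q\subseteq\U_{b_0}$ for which the span $F$ of the $m(Q_j)$ has maximal dimension.

Suppose $\sum e_jm(Q_j)=0$ with $e\neq0$. The weight vector $v:=\sum e_jQ_j$ is non-zero. Take $b$ much larger than $b_0$. Simple closed curves are projectively dense, so there is one, $c\in\U_b$, with $\omega(v,c)\neq0$ and $m(c)\notin F$. Draw $c$ and $Q_j$ so that they cross only in annuli about the cuffs. There $c$ spirals more tightly than $Q_j$, so all crossings have one sign, independent of $j$.

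By Lemma \ref{lem:coherent}, the curves $Q_j+r|\omega(Q_j,c)|c$ form a pants decomposition. It lies in $\U_b$ for large $r$. The combination of its $m$-vectors with coefficients $e_j$ is a non-zero multiple of $m(c)$. So these vectors span $F+\R m(c)$. Twisting along $P$ preserves $m$, and we contradict maximality. Thus $F=\R^h$, and we twist $Q$ back into $\U$.
\end{proof}

\subsection*{A family with nearly affine lengths.} Fix $Q$ as in Lemma \ref{lem:Q} and a non-resonant $X\in\mathcal T_g$. Fix $\gamma\in\G$ such that $\mu_j:=i(\gamma,Q_j)>0$ for all $j$. Applying a high power of a pseudo-Anosov to any curve of $\G$ produces such a $\gamma$. Define
\[
x(a,b):=T_P^bT_Q^a\gamma\in\G,\qquad \Omega:=[M,2M)^h\times[N,2N)^h,
\]
where $M\leq N$ are large integers.

\begin{proposition}\label{prop:family}
There are $m_0\in\Z^h$ and $c_0\in\R$ such that the following hold for $a\in[M,2M)^h$.
\begin{enumerate}
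\item For all $b$, $m(x(a,b))=m(a):=m_0+\sum_ja_j\mu_jm(Q_j)$. Moreover, $x(a,b)$ has $\succeq M$ crossings of each kind with each cuff.
\item Put $n(a,b):=(a,m_1(a)b_1,\dots,m_h(a)b_h)\in\Z^{2h}$. Let $f$ be the linear form with coefficients $\mu_jV(Q_j)$ and $\ell_i$. These are $\Q$-linearly independent logarithms of algebraic numbers.
\item For $p\in\Omega$, both $\ell_X(x(p))$ and $2\log\Theta_{x(p)}(0)$ equal $f(n(p))+c_0+O(e^{-c_1N})$ for a constant $c_1>0$. In particular, $\ell_X(x(p))\asymp MN$.
\item If $E\subseteq\Omega$ has density greater than $2/M$, then $n(E)$ affinely spans $\R^{2h}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Represent $T_Q^a\gamma$ by following $\gamma$ and going $a_j$ times around $Q_j$ at each crossing with $Q_j$. Project a lift to the tree dual to the lifts of $P$. We get bounded pieces alternating with long segments of the axes of lifts of the $Q_j$. Consecutive lifts have no common endpoint, so they cross boundedly many common lifts of $P$. Backtracking is therefore bounded independently of $a$.

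So, once all $a_j$ are large, increasing $a_j$ by one inserts $\mu_j$ periods of $Q_j$ into the reduced cyclic edge path. An arc is determined by two consecutive edges and a displacement by three. This proves (1). It also shows that the displacements of $T_Q^a\gamma$ are bounded and that $V(T_Q^a\gamma)=c_0+\sum a_j\mu_jV(Q_j)$.

Hence $V(x(p))=f(n(p))+c_0$, and all displacements of $x(p)$ are $\succeq N$. Lemmas \ref{lem:dominant} and \ref{lem:arcs}(1) give (3). Part (2) follows from \eqref{eq:V} and Lemma \ref{lem:Q}. For (4), a non-zero affine function of $n(a,b)$ is a non-zero polynomial of degree at most two in $(a,b)$. It vanishes on at most a fraction $2/M$ of $\Omega$.
\end{proof}

\subsection*{Recognizing the surface.}

\begin{proposition}\label{prop:recognize}
Let $M$ be large and $Y$ be a hyperbolic surface of genus $g$ with a pants decomposition $P'$. Suppose that, for all $a$ in a subset of $[M,2M)^h$ of density at least $M^{-1/2}$, there are a curve $x_a=x(a,b)$ with $b\in\Z^h$, a curve $\beta_a\in\G_k$ on $Y$, and a linear map $S_a$ such that
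\[
\Theta_{x_a}(u)=\Theta_{\beta_a}(S_au)\quad\text{for all }u\in\R^h.
\]
Then $Y$ is isometric to a surface obtained from $X$ by twists of size $O(1/M)$ along $P$. The constants do not depend on $P'$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:perm}, we may keep a fixed proportion of the $a$ and relabel $P'$ so that $S_a=\operatorname{diag}(\eta_i)$ with fixed signs $\eta_i$, and $m(\beta_a)=m(a)$. By \eqref{eq:vertex}, $J_{ij}(x_a)=\eta_i\eta_jJ_{ij}(\beta_a)$. The left side is positive whenever $P_i$ and $P_j$ bound a common pair of pants. So all $\eta_i$ agree. Reversing the orientation of $Y$ if necessary, we get $\Theta_{x_a}=\Theta_{\beta_a}$.

We first recover the pairs of pants. By Lemma \ref{lem:arcs}, each side of $J_{ij}(x_a)=J_{ij}(\beta_a)$ is a fixed linear function of $m(a)$ plus one of $O(1)$ constants. Fix these constants by passing to a further fixed proportion. The remaining $m(a)$ affinely span $\R^h$, so the linear functions agree. For $l\neq i,j$, the coefficient of $m_l$ is $-\frac12\sum\log\coth(d/2)$. Here the sum is over the pairs of pants with boundary labels $i,j,l$, and $d$ is the length of the seam from $i$ to $j$.

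If $g\geq3$, three distinct cuffs bound at most one pair of pants, and $2g-2$ such triples occur for $P$. If $g=2$, three distinct cuffs bound either none or two isometric ones. In both cases $P$ and $P'$ have the same labelled dual graph and the same seam lengths. A pair of pants is determined by its seams. So $Y$ is obtained from $X$ by twisting along $P$, and we transfer the labels of the seams to $Y$.

We now compare twists. Fix $a$ and $i$. The curves $x_a$ and $\beta_a$ have the same mean displacement $\theta_*=D_i/m_i$ along the $i$-th cuff. All their displacements there are $\theta_*+O(1)$. In \eqref{eq:trace}, take the coefficient at the grid point next to the vertex $\sigma$ in direction $i$, and divide by the coefficient at that vertex. The quotient is
\[
\sum e^{-\sigma_i\theta}\tanh(d/2)^{\nu_l}\tanh(d'/2)^{\nu_{l'}},\qquad\nu_l:=\sigma_i\sigma_l.
\]
The sum is over the crossings of the $i$-th cuff, whose adjacent arcs have lengths $d,d'$ and lead to the cuffs $l,l'$.

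Fix $\sigma_i$ and regard this as a function of the signs $\nu_l$, $l\neq i$. All but $O(1)$ crossings lie between two seams. If $g\geq3$, the four pairs of seams give four linearly independent functions, because the four neighboring cuffs are distinct. If $g=2$, they give the three independent functions $t_l^{2\nu_l}$, $t_{l'}^{2\nu_{l'}}$, $t_l^{\nu_l}t_{l'}^{\nu_{l'}}$ with $0<t_l,t_{l'}<1$. The first two of these correspond to the two kinds of crossings. Comparing coefficients, for each kind and each sign, the sums
\[
\sum_{\text{crossings of that kind}}e^{\pm(\theta-\theta_*)}
\]
for $x_a$ and for $\beta_a$ differ by $O(1)$.

For $x_a$ these sums are $\succeq M$. So $\beta_a$ also has $\succeq M$ crossings of each kind. By Lemma \ref{lem:arcs}(4), the crossings of the first kind have a common displacement $\theta$ for $x_a$ and $\theta'$ for $\beta_a$. Dividing the sums for the two signs gives $\theta'=\theta+O(1/M)$. Modulo $\ell_i$, these are the twist parameters of $Y$ and $X$.
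\end{proof}

\section{From equal lengths to equal trace polynomials}

\subsection*{Outline of this section.} We keep the data of \S5 and fix a hyperbolic surface $Y$ of genus at most $g$. Let $C_0\geq1$ bound the exponents for $Y$ in Proposition \ref{prop:cells}, in Theorem \ref{theo:BS}, and in the covering bound for $\mathcal D$. For large $N$ put
\[
M:=\lfloor N^{1/(C_0+h+2)}\rfloor,\qquad R:=M^{1/(9C_0)},\qquad L:=MN.
\]
The goal is the following result.

\begin{theorem}\label{theo:match}
Let $N$ be large. Suppose that for at least half of the $p\in\Omega$ there is $\beta(p)\in\G_k$ on $Y$ with $\ell_Y(\beta(p))=\ell_X(x(p))$. Then $Y$ has genus $g$ and satisfies the hypothesis of Proposition \ref{prop:recognize}.
\end{theorem}

We assume its hypothesis throughout, and let $y(p)$ be the multicurve assigned to $\beta(p)$ by Theorem \ref{theo:track}. Both $A\lessapprox B$ and $A=\tO(B)$ indicate a bound by $(\log N)^CB$. A subset of a box is \emph{dense} if its density is $\gtrapprox1$. Since $R$ grows like a power of $N$, it dominates every quantity that is $\tO(1)$.

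\subsection*{The matching is affine.} Let $\phi$ be a fixed linear form on $\R^r$ whose coefficients are $\Q$-linearly independent logarithms of algebraic numbers. By \cite[Theorem 3.1]{Bak75}, there is $B>0$ with
\begin{equation}\label{eq:baker}
|\phi(v)|\geq(2|v|)^{-B}\quad\text{for all }v\in\Z^r\setminus\{0\}.
\end{equation}

\begin{lemma}\label{lem:affine}
There is $K=K(\phi)$ such that the following holds for large $N$. Let $n_p\in\Z^r$ and $y_p\in\Z^{r'}$, with $r'\leq r$, be families of vectors of norm at most $N^2$. Suppose the $n_p$ affinely span $\R^r$ and $|\phi(n_p)-\psi(y_p)|\leq N^{-K}$ for an affine function $\psi$. Then $r'=r$ and $y_p=An_p+w$ for a vector $w$ and an invertible matrix $A$ with $\|A^{\pm1}\|\leq N^C$.
\end{lemma}

\begin{proof}
Consider a minimal relation $\sum c_py_p=0$ with $\sum c_p=0$. It involves at most $r+2$ indices. By Cramer's rule we may take the $c_p$ to be integers of size $O(N^{2r+2})$. Then $v:=\sum c_pn_p$ satisfies $|v|\preceq N^{2r+4}$ and $|\phi(v)|\preceq N^{2r+2-K}$. For $K=(B+1)(2r+5)$, \eqref{eq:baker} forces $v=0$. Minimal relations generate all relations, so $n_p$ is an affine function of $y_p$. This function is onto $\R^r$, hence bijective. The norm bounds follow from Cramer's rule.
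\end{proof}

\begin{proposition}\label{prop:step1}
The surface $Y$ has genus $g$. There are a dense set $E\subseteq\Omega$, a train track $\tau$, an isomorphism $A\colon\R^{2h}\to W(\tau)$, and a vector $w$ such that $y(p)=An(p)+w\in V(\tau)$ for $p\in E$. Moreover, all $y,y'$ in the convex hull $\K$ of $y(E)$ satisfy
\begin{equation}\label{eq:small}
|y|\preceq L,\qquad i(y,y')\preceq L^2/R.
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:cells} and the thinness of $\mathcal D$ with parameter $(K(f)+3)\log N$. This sorts the matched $p$ into $\tO(1)$ classes. On each class, the $y(p)$ lie in one $V(\tau)$, and $f(n(p))$ is within $N^{-K(f)}$ of one affine function of $y(p)$. Let $E$ be the largest class. Proposition \ref{prop:family}(4) and Lemma \ref{lem:affine} give all assertions except the bound on $i(y,y')$.

Sort $E$ again, now with parameter $R$. There are at most $M^{1/4}$ classes. Discard those of density below $M^{-1/2}$ in $\Omega$, which leaves $E$ dense. On a remaining class there are a linear function $\lambda$ and a constant $c'$ such that
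\[
\lambda(An(p)+w)+c'=f(n(p))+O(Le^{-R}),
\]
and $\ell_Y=\lambda+O(Le^{-R})$ on the convex hull of its multicurves. The $n(p)$ of the class affinely span. So Cramer's rule gives $\|\lambda-f\circ A^{-1}\|\leq N^Ce^{-R}$. Although $c'$ depends on the class, this approximation to $\lambda$ does not.

Thus the convex function $F:=\ell_Y-f\circ A^{-1}$ satisfies $|F|\leq e^{-R/2}$ on the convex hull of each class. Such a hull contains a full-dimensional lattice simplex, and hence a ball of radius $N^{-C}$. Convexity along lines through the center of that ball gives $F\geq-N^{C}e^{-R/2}$ on $\K$, for a larger $C$. So, for $y,y'\in y(E)$,
\[
\ell_Y(y)+\ell_Y(y')-\ell_Y(y+y')=F(y)+F(y')-2F\big(\tfrac{y+y'}2\big)\leq e^{-R/3}.
\]
Proposition \ref{prop:flat} gives \eqref{eq:small} on $y(E)$. The bound extends to $\K$ because $i$ is convex in each variable.
\end{proof}

\subsection*{Finding a pants decomposition.} Let $e_1,\dots,e_h$ be the last $h$ basis vectors of $\R^{2h}$, and let $\Lambda$ be the span of the $Ae_i$. Increasing $b_i$ by one adds $m_i(a)Ae_i$ to $An(a,b)+w$.

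\begin{proposition}\label{prop:step2}
There are a pants decomposition $P'$ of $Y$ carried by $\tau$ and a dense set $E_1\subseteq E$ with the following properties. The curves $P'_j$ form a basis of $\Lambda$ and have lengths $\ell'_j\lessapprox1$. If $\sum\xi_j(p)P'_j$ is the orthogonal projection of $An(p)+w$ to $\Lambda$, then, for $p=(a,b)\in E_1$ and every $j$:
\begin{enumerate}
\item $y(p)=\sum_l\xi_l(p)P'_l+\tO(L/R)$ and $\xi_j(p)\gtrapprox L$;
\item $i(y(p),P'_j)$ is $\tO(L/R)$ and depends only on $a$;
\item the affine function $\xi_j(a,\cdot)$ has a partial derivative of absolute value $\gtrapprox M$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin by bounding the vectors $Ae_i$ and their denominators. Fix $i$. For a dense set of $a$, some line over $a$ in the $b_i$ direction contains $\gtrapprox N$ points of $E$. Two of these points are $\gtrapprox N$ apart, so $|Ae_i|\lessapprox1$. Two of them are at a distance $q\lessapprox1$, so $q\,m_i(a)Ae_i$ is integral. A dense set of $a$ share the same $q$. Two of those differ only in the first coordinate, by some $0<r\lessapprox1$. Subtracting, $qr\mu_1m_i(Q_1)Ae_i$ is integral. So there are positive integers $q_i\lessapprox1$ such that the vectors $v_i:=q_iAe_i$ are integral and $|v_i|\lessapprox1$.

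Let $\delta$ be the density of $E$. On each line in each $b_i$ direction, delete the first and last $\lfloor\delta N/4h\rfloor$ points of $E$. The remaining set $E_1$ has density at least $\delta/2$. By convexity there is $\rho\gtrapprox L$ such that
\begin{equation}\label{eq:deep}
y(p)+\sum_i[-\rho,\rho]\,v_i\subseteq\K\quad\text{for all }p\in E_1.
\end{equation}
Since $|\omega|\leq i$, \eqref{eq:small} and \eqref{eq:deep} give $|\omega(v_i,v_j)|\lessapprox1/R$, and $|\omega(v_i,y)|\lessapprox L/R$ for $y\in\K$. The numbers $\omega(v_i,v_j)$ have bounded denominators, so they vanish. As $\dim\Lambda=h$, the space $\Lambda$ is the common kernel of the forms $\omega(v_i,\cdot)$. By Cramer's rule, $\K$ lies within $\tO(L/R)$ of $\Lambda$.

We use the following observation twice. Let $z,z'$ be integer vectors of $W(\tau)$ such that $sz$ and $s'z'$ lie within $\tO(L/R)$ of $\K$, where $s,s'\gtrapprox L$. Their weights are integers greater than $-1$, so they are multicurves, of norm $\tO(1)$. Theorem \ref{theo:convex} and \eqref{eq:small} give $i(z,z')\lessapprox1/R$, so $i(z,z')=0$. They also give $i(z,y)\lessapprox L/R$ for $y\in\K$.

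Project the left side of \eqref{eq:deep} to $\Lambda$ and divide by $\rho$. The result contains points $z,z+v_1,\dots,z+v_h$ with $z\in\bigoplus\Z v_i$. By the observation, these are mutually disjoint multicurves. Together they have at most $h$ distinct components, and the span of these components contains $\Lambda$. So the components form a pants decomposition $P'$ and a basis of $\Lambda$. Also $|P'_j|\lessapprox1$, and $i(P'_j,y)\lessapprox L/R$ for $y\in\K$.

The change of basis matrices between the $v_i$ and the $P'_j$ have rational entries with numerators and denominators $\tO(1)$. This proves (3). It also gives an integer $\rho'\gtrapprox L$ such that $y(p)+\sum_j[-2\rho',2\rho']P'_j\subseteq\K$ for $p\in E_1$. By the observation, $\sum_j(\lfloor\xi_j(p)/\rho'\rfloor-1)P'_j$ is a multicurve disjoint from $P'$. It is therefore supported on $P'$, and its coefficients are non-negative. This proves (1).

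Finally, $y(p)-\rho'P'_j\in\K$ is a multicurve meeting $P'_j$ fewer than $\rho'$ times. By Lemma \ref{lem:coherent}(2), $i(y(p),P'_j)=|\omega(y(p),P'_j)|$. This does not depend on $b$, because $\omega$ vanishes on $\Lambda$.
\end{proof}

\subsection*{The matched curves spiral.} We now transfer this information from $y(p)$ back to $\beta(p)$. Arcs and displacements on $Y$ refer to $P'$, and $m'_j:=i(\beta(p),P'_j)$.

The cuffs of $P'$ have lengths between the systole of $Y$ and $\tO(1)$. By the hexagon formula, the seams have length $\tO(1)$. So does every arc or closed curve in a pair of pants with at most $k$ self-intersections, since it crosses the seams $O(1)$ times. By the collar lemma, every arc has length at least $e^{-\tO(1)}$.

\begin{proposition}\label{prop:step3}
Let $p\in E_1$ and $\beta=\beta(p)$. Then $0<m'_j\lessapprox L/R$ for all $j$. The displacements along $P'_j$ have a common sign $\sigma_j$ and absolute value $\gtrapprox R$. Moreover,
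\begin{gather}
|D_j(\beta)|=\xi_j(p)\ell'_j+\tO(L/R),\label{eq:D}\\
\Delta(p):=2\log\Theta_\beta(0)-V^\sigma(\beta)=\exp\Big(-\min_j\frac{|D_j(\beta)|}{m'_j}+\tO(1)\Big).\label{eq:Delta}
\end{gather}
\end{proposition}

\begin{proof}
Theorem \ref{theo:track} gives $m'_j=i(y(p),P'_j)+\tO(1)\lessapprox L/R$. As $\ell_Y(\beta)\asymp L$, the curve $\beta$ does not lie in a pair of pants. Choose a simple curve $\alpha_j$ that crosses $P'_j$ exactly $\iota\in\{1,2\}$ times and misses the other cuffs. After twisting, it has length $\tO(1)$. By Theorems \ref{theo:convex} and \ref{theo:track} and Proposition \ref{prop:step2}(1),
\[
i(\beta,\alpha_j)=\iota\,\xi_j(p)+\tO(L/R).
\]
Let $D_j^*$ be the sum of the absolute displacements along $P'_j$. The broken geodesic representing $\beta$ meets $\alpha_j$ at most $\iota D_j^*/\ell'_j+\tO(L/R)$ times. Hence
\begin{equation}\label{eq:lower}
D_j^*\geq\xi_j(p)\ell'_j-\tO(L/R)\gtrapprox L.
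\end{equation}
So some displacement along $P'_j$ has absolute value $\gtrapprox R$. By Lemma \ref{lem:arcs}(3), all of them do, they have one sign, and $D_j^*=|D_j|$. Lemma \ref{lem:dominant} now gives \eqref{eq:Delta}, as well as $\ell_Y(\beta)=\sum|D_j|+\tO(L/R)$. On the other hand,
\[
\ell_Y(\beta)=\ell_Y(y(p))+O(1)=\sum_j\xi_j(p)\ell'_j+\tO(L/R).
\]
Together with \eqref{eq:lower}, this gives \eqref{eq:D}.
\end{proof}

\subsection*{Equality of trace polynomials.}

\begin{proof}[Proof of Theorem \ref{theo:match}]
For a dense set of $a$, the set $\mathcal B$ of those $b$ with $(a,b)\in E_1$ is dense. Fix such an $a$. By Proposition \ref{prop:step2}(2) and Theorem \ref{theo:track}, the vector $m'$ takes $\tO(1)$ values on $\mathcal B$. Using Lemma \ref{lem:arcs}(1), shrink $\mathcal B$ to a dense set on which $m'$, the signs $\sigma_j$, and the multiplicities of all arcs of $\beta(a,b)$ are constant.

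The multiplicities determine the feet of the arcs on each cuff, and hence determine $D_j$ modulo $\ell'_j$. So $|D_j|=t_j(b)\ell'_j+\mathrm{const}$ with integers $t_j(b)=O(L)$, and $V^\sigma(\beta)$ is an affine function of $t(b)$. Equality of lengths and Proposition \ref{prop:family}(3) give
\begin{equation}\label{eq:equal}
f(n(a,b))+c_0-V^\sigma(\beta(a,b))=\Delta(a,b)+O(e^{-c_1N}).
\end{equation}
The right side is $O(e^{-\sqrt R})$. Apply Lemma \ref{lem:affine} to the form with coefficients $\ell_i$ and the vectors $(m_i(a)b_i)_i$ and $t(b)$. It shows that $t(b)$ is affine in $b$. So the left side of \eqref{eq:equal} is an affine function $G(b)$ on $\mathcal B$.

We claim that $m'=O(M)$. It suffices to find one $b\in\mathcal B$ with $\min_j|D_j|/m'_j>c_1N/2$. Suppose there is none. Then \eqref{eq:Delta} and \eqref{eq:equal} give $G(b)\asymp\Delta(a,b)>0$ on $\mathcal B$. Pass to a dense subset on which one index $j$ attains the minimum. Choose a direction $b_i$ in which $\xi_j$ has slope of absolute value $\gtrapprox M$. Some line in that direction contains three points of the subset at mutual distances $\gtrapprox N$.

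By \eqref{eq:D}, $|D_j|$ is monotone on these points with increments $\gtrapprox L$. So $|D_j|/m'_j$ has increments $\gtrapprox R$. By \eqref{eq:Delta}, the value of $G$ at the middle point is less than $e^{-\sqrt R}$ times its value at one of the outer points. But $G$ is affine and positive at both outer points, so that ratio is at least $1/N$. This contradiction proves the claim.

By Lemma \ref{lem:arcs}(3), twisting $\beta(a,b)$ along $P'$ can make all its displacements $\tO(1)$. By the claim, the resulting curve has length $\tO(M)$. Theorem \ref{theo:BS} leaves $\tO(M^{C_0})$ possibilities for it. So there are a set $\mathcal B'\subseteq\mathcal B$ of density at least $M^{-C_0-1}$ in $[N,2N)^h$ and a point $b^*\in\mathcal B'$ such that
\[
\beta(a,b)=T_{P'}^{r(b)}\beta(a,b^*)\quad\text{for }b\in\mathcal B'.
\]
Comparing total displacements gives $r_j(b)=\sigma_j(t_j(b)-t_j(b^*))/m'_j$, which is linear in $b-b^*$. Thus there is a linear map $S_a$ such that
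\[
\Theta_{x(a,b^*)}(u)-\Theta_{\beta(a,b^*)}(S_au)
\]
vanishes at $u=((b_i-b_i^*)\ell_i)_i$ for all $b\in\mathcal B'$. This exponential polynomial has $O(M^h)$ terms, and $N\geq M^{C_0+h+2}$. By Lemma \ref{lem:zeros}, it vanishes identically.
\end{proof}

\section{Proofs of the main results}

\subsection*{Outline of this section.} We prove Theorem \ref{theo:main2} for algebraic holonomy and reduce the general case to this one. Theorem \ref{theo:main} then follows.

\begin{proof}[Proof of Theorem \ref{theo:main2}]
Choose $k$ bounding the self-intersection numbers in both families. Suppose first that the holonomy of $X$ has algebraic entries. By Proposition \ref{prop:nonres}, we can mark $X$ so that it is non-resonant.

Suppose the hypothesis of Theorem \ref{theo:match} holds for infinitely many $N$. By Proposition \ref{prop:recognize}, $Y$ is then isometric to surfaces arbitrarily close to $X$. Moduli space is Hausdorff, so $Y$ is isometric to $X$, contrary to assumption. Hence, for all large $N$, more than half of the $p\in\Omega$ satisfy $\ell_X(x(p))\notin\LL_{\G'}(Y)$. The map $n$ is injective, so these lengths are pairwise distinct by Proposition \ref{prop:family}(3) and \eqref{eq:baker}. They are $O(MN)$, and $|\Omega|=(MN)^{3g-3}$. Consecutive values of $MN$ have bounded ratio, so the estimate holds for all large $L$.

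In general, lift the holonomies of $X$ and $Y$ to $\mathrm{SL}(2,\R)$. On pairs $(\varrho,\varrho')$ of representations of the two fundamental groups, impose the equations
\begin{align*}
\operatorname{tr}^2\varrho(\alpha)&=\operatorname{tr}^2\varrho'(\beta)&&\text{whenever }\ell_X(\alpha)=\ell_Y(\beta),\\
\operatorname{tr}^2\varrho(\alpha)&=\operatorname{tr}^2\varrho(\alpha')&&\text{whenever }\ell_X(\alpha)=\ell_X(\alpha').
\end{align*}
They define a real algebraic set over $\Q$. By the Tarski--Seidenberg theorem, its points with algebraic coordinates are dense in it. Cocompact Fuchsian representations form an open set. So there are non-isometric surfaces $X',Y'$ with algebraic holonomy that satisfy all these equalities of lengths, and such that $\ell_X\leq2\ell_{X'}$.

The first case provides $\succeq L^{3g-3}$ curves of $\G$ whose lengths on $X'$ are distinct, at most $L/2$, and not in $\LL_{\G'}(Y')$. By the equations above, their lengths on $X$ are distinct, at most $L$, and not in $\LL_{\G'}(Y)$.
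\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Exchange the surfaces if necessary so that the genus of $Y$ is at most that of $X$. If they were not isometric, Theorem \ref{theo:main2} would make $\LL_\G(X)\setminus\LL_{\G'}(Y)$ infinite.
\end{proof}

\appendix

\section{Non-resonant markings}

\subsection*{Outline of this appendix.} We prove Proposition \ref{prop:nonres} by applying the following theorem to a twist line in $\mathcal T_g$.

\begin{theorem}[{\cite[Theorem 1]{BMZ99}}]\label{theo:BMZ}
Let $\mathcal C\subseteq\mathbf G_m^n$, $n\geq2$, be an irreducible curve over $\overline\Q$ on which no non-trivial monomial is constant. Then the algebraic points of $\mathcal C$ with multiplicatively dependent coordinates have bounded Weil height.
\end{theorem}

\subsection*{Algebraic functions on Teichm\"uller space.} Let $\mathcal A$ be the $\Q$-algebra of analytic functions on $\mathcal T_g$ generated by $\cosh(\ell(\alpha)/2)$, for all closed curves $\alpha$. It is invariant under the mapping class group. Given a simple closed curve $c$ and $Z\in\mathcal T_g$, let $Z_r$ be the result of twisting $Z$ by $r$ along $c$. For $F\in\mathcal A$, the function $F(Z_r)$ is a Laurent polynomial in $z=e^{r/2}$ whose degree is bounded independently of $Z$. The surfaces $Z_r$ with $r\in\ell_Z(c)\Z$ form the orbit of $Z$ under $T_c$.

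\begin{lemma}\label{lem:zariski}
A non-zero analytic function on $\mathcal T_g$ that is algebraic over $\mathcal A$ does not vanish on a whole mapping class group orbit.
\end{lemma}

\begin{proof}
Such a function divides the constant term of its minimal equation, so it suffices to treat elements of $\mathcal A$. Let $I\subseteq\mathcal A$ be the ideal of an orbit. Its zero set is closed and invariant under the mapping class group. If $Z$ is in this set and $F\in I$, then $F(Z_r)$ has infinitely many zeroes, so it vanishes identically. The zero set is therefore invariant under all twist flows, and by continuity under all earthquakes. By the earthquake theorem \cite{Ker83}, it is all of $\mathcal T_g$.
\end{proof}

Let $w_1,\dots,w_{2h}$ be the functions $e^{\ell_i},e^{s_i}$. They are algebraic over $\mathcal A$. Indeed, the hexagon and pentagon formulas show this for the exponentials of the lengths of simple orthogeodesics, and of the distances between their feet within a pair of pants. For a simple curve crossing only $P_i$, twice, \eqref{eq:trace} is then a quadratic equation for $e^{\tau_i}$.

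Fix a polynomial equation over $\mathcal A$ for each $w_j$, and let $F_0\neq0$ be the product of their leading coefficients. Fix a simple closed curve $c$ crossing every $P_i$. If $F_0(Z)\neq0$, each $w_j(Z_r)$ is an algebraic function of $z$, satisfying an equation of bidegree bounded independently of $Z$. For $v\in\Z^{2h}$ write $w^v:=\prod w_j^{v_j}$.

\begin{lemma}\label{lem:moves}
If $v\neq0$, then $w^v\circ T_c\neq w^v$.
\end{lemma}

\begin{proof}
Suppose equality holds. For $Z$ in the dense set $\{F_0\neq0\}$, the algebraic function $w^v(Z_r)$ takes one value infinitely often, so it is constant. Thus $H:=\log w^v$ is invariant under the twist flow of $c$. By Wolpert's formulas \cite{Wol85}, this is the Hamiltonian flow of $\ell(c)$ for the form $\sum d\ell_i\wedge d\tau_i$, up to normalization. So $\ell(c)$ is constant along the Hamiltonian flow of $H$.

Write $H=\sum a_i\ell_i+\sum b_is_i$. Since $s_i-\tau_i$ depends only on the cuff lengths, this flow changes $(\ell_i)_i$ with constant velocity $\pm b$, and it exists as long as all $\ell_i>0$. If $b\neq0$, some $\ell_i$ tends to zero in one time direction, and $\ell(c)\to\infty$ by the collar lemma. If $b=0$, the flow is a non-trivial linear twist along $P$, and $\ell(c)\to\infty$ by \eqref{eq:trace}. Both are contradictions.
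\end{proof}

\subsection*{Multiplicative independence.}

\begin{proof}[Proof of Proposition \ref{prop:nonres}]
Suppose $F_0(Z)\neq0$. On the compact Riemann surface of the field generated by $z$ and the $w_j(Z_r)$, each $w_j$ has degree bounded independently of $Z$. A monomial $w^v$ is constant there exactly when the corresponding combination of the divisors of the $w_j$ vanishes. By Cramer's rule there is $B$, independent of $Z$, such that if this happens for some $v\neq0$, then it happens for some $v$ with $0<|v|\leq B$.

By Lemmas \ref{lem:zariski} and \ref{lem:moves}, the orbit of $X$ contains a point $Z$ at which
\[
F_0\cdot\prod_{0<|v|\leq B}(w^v\circ T_c-w^v)\neq0.
\]
No non-trivial monomial is constant on the twist line of $Z$. All values of $\mathcal A$ on the orbit lie in one number field. Interpolating at $r\in\ell_Z(c)\Z$, the Laurent polynomials $F(Z_r)$, $F\in\mathcal A$, have algebraic coefficients. Hence the Zariski closure of $\{w(Z_r):r\in\R\}$ is a curve satisfying the hypotheses of Theorem \ref{theo:BMZ}.

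All but finitely many of the points $w(T_c^nZ)$ are algebraic of bounded degree. Infinitely many of them are distinct, because $\ell_1(T_c^nZ)\to\infty$. By Northcott's theorem their heights are unbounded. So one of them has multiplicatively independent algebraic coordinates, and the corresponding surface is non-resonant.
\end{proof}

\end{document}
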